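\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\bT}{\mathbb{T}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fb}{\mathbf{b}}
\newcommand{\fc}{\mathbf{c}}
\newcommand{\fr}{\mathbf{r}}
\newcommand{\fs}{\mathbf{s}}
\newcommand{\ft}{\mathbf{t}}
\newcommand{\pP}{\mathbf{P}}
\newcommand{\pE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dep}{\operatorname{depth}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[An invariance principle for the Aldous diffusion]{An invariance principle for the Aldous diffusion: Down-up chains on Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

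\begin{abstract}
Take a critical Galton--Watson tree conditioned to have $n$ vertices, or $n$ leaves. Let it evolve by repeatedly deleting a vertex with at most one child and inserting it again, reversibly, at a random place. The deletion probability may be any function of the vertex's local surroundings that is bounded away from zero. Under a tail condition on the offspring law, we prove that the stationary chain, observed on the time scale $n^2$, converges as a process in the Gromov--Hausdorff--Prokhorov topology to the Aldous diffusion run at a constant speed. The speed is given by a variational formula. This establishes, for a class that includes Cayley trees, plane trees and multifurcating phylogenetic trees, the universality predicted by Forman, Pal, Rizzolo and Winkel. In place of intertwining, the proof uses a signed version of R\'emy's algorithm and homogenization.
\end{abstract}

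\maketitle

\section{Introduction}

One step of the Aldous chain \cite{Aldous00} takes a uniformly chosen leaf off a binary tree with $n$ leaves and puts it back on a uniformly chosen edge. Its relaxation time \cite{Schweinsberg02} and its mixing time \cite{FT} are of order $n^2$. Aldous \cite{AldousProblem} conjectured that on this time scale the chain approximates a diffusion whose stationary law is that of the Brownian continuum random tree (BCRT). L\"ohr, Mytnik and Winter \cite{LMW} proved a version of this for trees without distances. Forman, Pal, Rizzolo and Winkel found consistent Markovian projections of the chain \cite{FPRW18}, and went on to construct the \emph{Aldous diffusion} $(\cT(t))_{t\ge0}$ in \cite{FPRW23}. This is a stationary, path-continuous Markov process in the space of rooted, weighted, compact real trees with the Gromov--Hausdorff--Prokhorov (GHP) topology. They proved that the stationary Aldous chain on rooted trees, driven by a Poisson clock and rescaled, converges to it in finite-dimensional distributions. We normalize $\cT$ so that in this theorem the clock has rate $(2+o(1))n^2$ and edges have length $1/\sqrt{2n}$. Then $\cT(t)$ is coded by twice a standard Brownian excursion.

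These limit theorems concern a single, exactly solvable chain. The BCRT, by contrast, is the limit of all conditioned critical Galton--Watson trees with finite variance \cite{CRT3}. In this paper we prove a dynamical counterpart of that invariance principle.

Let $p=(p_k)_{k\ge0}$ be an offspring law with mean $1$ and variance $\sigma^2\in(0,\infty)$. A finite plane tree $\ft$ has weight $w(\ft)=\prod_u p_{k(u)}$, where $k(u)$ is the number of children of the vertex $u$. Only trees of positive weight are considered. The \emph{fringe subtree} $\ft_u$ consists of $u$ and its descendants.

\begin{defn}[Sites and deletion]\label{defn:sites}
We work in either of two settings.
\begin{enumerate}
\item[(V)] Every vertex is called a \emph{site}, and $k_0:=1$.
\item[(L)] We have $p_1=0$, only the leaves are called sites, and $k_0:=2$.
\end{enumerate}
The \emph{size} $|\ft|$ is the number of sites. A site is \emph{removable} if it has at most one child. If $v$ is removable and $|\ft|\ge2$, the tree $\ft-v$ of size $|\ft|-1$ is formed as follows. If $v$ has a child, replace $\ft_v$ by the fringe subtree of that child. If $v$ is a leaf, erase it, and in setting (L) also contract away its parent if only one child remains.
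\end{defn}

Let $\bG_n$ be the set of trees of size $n$, let $z_n$ be its total weight, and let $T_n$ have law $\pi_n=w/z_n$ on $\bG_n$. Put $\kappa=1$ in (V) and $\kappa=1/p_0$ in (L). Throughout we assume that
\begin{equation}\label{eq:H}\tag{H}
\sum_{k\ge k_0}\frac1{p_k}\Big(\sum_{j\ge k}j^9p_j\Big)^2<\infty\qquad(\text{with }0/0=0).
\end{equation}
In particular, $\{k\ge1\colon p_k>0\}$ is an interval beginning at $k_0$. Given this, \eqref{eq:H} holds if $p$ has finite support, if $(p_k)_{k\ge k_0}$ is log-concave, or if $p_k\asymp k^{-\beta}$ with $\beta>21$.

A function $h(\ft,v)$ of a tree and one of its sites is \emph{local} if it is bounded and there is an integer $r$, its \emph{range}, such that $h(\ft,v)=h(\ft_u,v)$ whenever $u$ is the $r$th ancestor of $v$.

\begin{defn}[Galton--Watson down-up chain]\label{defn:chain}
Fix $a_0>0$ and a local function $a$ that takes values in $[a_0,1]$ at removable sites and vanishes at all other sites. For $n\ge2$, a transition from $\ft\in\bG_n$ is made as follows.
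\begin{enumerate}[(i)]
\item Down-move: choose a uniform site $v$. With probability $1-a(\ft,v)$, stay at $\ft$. Otherwise form $\ft-v$ and go to (ii).
\item Up-move: among all pairs $(\ft',v')$ with $\ft'-v'=\ft-v$, choose one with probability proportional to $w(\ft')a(\ft',v')$, and move to $\ft'$.
\end{enumerate}
\end{defn}

The transition matrix $P_n$ is reversible with respect to $\pi_n$. We write $\epsilon\cdot\ft$ for the rooted tree $\ft$ with edges of length $\epsilon$ and the uniform probability measure on its sites.

\begin{thm}[Invariance principle]\label{thm:main}
Let $(T_n(j))_{j\ge0}$ be the chain of Definition \ref{defn:chain}, started from $\pi_n$. There is a constant $D=D(p,a)\in(0,1]$, given by \eqref{eq:D}, such that
\[
\Big(\frac{\sigma}{\sqrt{\kappa n}}\cdot T_n(\lfloor 2n^2t\rfloor)\Big)_{t\ge0}\ \underset{n\to\infty}{\overset{d}{\longrightarrow}}\ \big(\cT(Dt)\big)_{t\ge0}
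\]
in the Skorokhod space of paths for the GHP topology.
\end{thm}

The main step concerns the shapes of sampled subtrees. As in \cite{FPRW18}, let $\bT_{[k]}$ be the set of rooted, unordered binary trees with leaves labeled $1,\dots,k$. We call these \emph{shapes}. For $\fs\in\bT_{[k]}$, let $F_\fs(\ft)$ be the probability that $k$ distinct uniform sites of $\ft$ span $\fs$. A \emph{polynomial} is a formal linear combination of the $F_\fs$, where $k=1$ gives the constant $1$. Set $\cL1=0$ and
\begin{equation}\label{eq:L}
\cL F_\fs=\sum_{i=1}^kF_{\fs-i}-k(2k-3)F_\fs,\qquad \fs\in\bT_{[k]},\ k\ge2,
\end{equation}
with the leaves of $\fs-i$ relabeled by rank. This is the rooted form of the generator in \cite{LMW}. It is block triangular with distinct scalar diagonal blocks, so every polynomial is a finite sum of eigenvectors.

\begin{thm}[Convergence of semigroups]\label{thm:semigroup}
If $F$ is a polynomial and $j_n/(2n^2)\to t\in[0,\infty)$, then $P_n^{j_n}F-e^{Dt\cL}F\to0$ in $L^2(\pi_n)$. The same holds with $e^{j_n(P_n-I)}$ in place of $P_n^{j_n}$.
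\end{thm}

For the Aldous chain this is a direct calculation, since a fringe subtree with $m$ leaves always has $m$ places for a deletion and $2m-1$ edges for an insertion. In general the corresponding rates depend on the whole subtree and fluctuate at order $\sqrt m$. This overwhelms the term of order one that should produce the limiting drift, and one cannot expect $n^2(P_n-I)F$ to converge.

Our proof has three parts. In Section \ref{sec:rule} we construct \emph{signed} deletion weights that carry $\pi_n$ exactly to $\pi_{n-1}$ and are asymptotically local. In Sections \ref{sec:forms} and \ref{sec:semigroup} we show that these weights satisfy an integration by parts formula with the universal operator $\cL$, and that the true dynamics can be exchanged for them at the price of the factor $D$. Section \ref{sec:tight} proves tightness and identifies the limit.

\subsection{Connection to the universality conjecture}

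In the introduction to \cite{FPRW23}, the authors predict that their scaling limit is one case of an invariance principle in which the Aldous diffusion is the universal limit. Theorem \ref{thm:main} is, to our knowledge, the first such principle. Earlier scaling limits of down-up chains rest on exact intertwining or commutation relations. See \cite{BO,Fulman}, the general framework of F\'eray and Rivera-Lopez \cite{FRL}, and \cite{NW,Sorensen} for other solvable chains on trees. We assume no relation of this kind.

Several of our tools have older sources. The deletion weights stand in for R\'emy's algorithm \cite{Remy}. We build them by recursion at the root, as Luczak and Winkler \cite{LW} and Fleurat \cite{Fleurat} build their growth couplings. Those couplings only add leaves, and in the binary case they concentrate on a vanishing fraction of the tree \cite{CCS}, whereas we need weights that are spread over all of it. Closed forms and the variational formula come from the non-gradient method of Varadhan \cite{Varadhan} and Quastel \cite{Quastel} for lattice gases. That method usually requires a sharp spectral gap estimate, which the deletion weights allow us to avoid. We pass to the limit with Tartar's oscillating test functions \cite{Tartar}.

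We treat only stationary chains, and we do not claim that \eqref{eq:H} is optimal. Moves that exchange two branch points, such as rotations, fall outside Definition \ref{defn:chain}.

\subsection{Examples}\label{sec:examples}

In the first three examples, $a=1$ at every removable site.
\begin{enumerate}[(i)]
\item \emph{Cayley trees.} Take (V) with $p$ Poisson, and forget the planar order. A uniform vertex is cut out if it has at most one child. It returns as a new leaf child or as the new parent of some vertex, all $2(n-1)$ options being equally likely.
\item \emph{Uniform plane trees.} Take (V) with $p_k=2^{-k-1}$. The deleted vertex returns as a leaf in some corner or as the new parent of some vertex, again uniformly.
\item \emph{Multifurcating trees.} Setting (L) covers uniform Schr\"oder trees and uniform phylogenetic trees with unrestricted degrees.
\item \emph{Perturbations of the Aldous chain.} Take (L) with $p_0=p_2=1/2$. For $a=1$, forgetting the order gives the unlabeled Aldous chain, and $D=1$. Other choices of $a$ might, for instance, favor leaves that lie in cherries.
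\end{enumerate}
In general $D$ is not the average of $a$. For Cayley trees that average is $2/e$, and we show after Lemma \ref{lem:slope} that $D<2/e$.

\section{Galton--Watson trees seen from sampled sites}

\subsection{Preliminaries}

Constants $c,C>0$ may depend on $p$, on $a$, and on a fixed shape or polynomial. The one-vertex tree is written $\bullet$. For a function $f$ on trees, put $\nabla f(\ft,v)=f(\ft)-f(\ft-v)$ when $\ft-v$ is defined, and $\nabla f(\ft,v)=0$ otherwise. We use the static invariance principle
\begin{equation}\label{eq:static}
\frac{\sigma}{\sqrt{\kappa n}}\cdot T_n\overset{d}{\longrightarrow}\cT(0)\qquad\text{in the GHP topology},
\end{equation}
from \cite{CRT3} in (V) and from \cite{Kortchemski,Rizzolo} in (L).

The series $Z(x)=\sum z_nx^n$ solves $Z=x\phi(Z)$, where $\phi(y)=\sum p_ky^k$ in (V) and $\phi(y)=p_0/(1-\sum_{k\ge2}p_ky^{k-1})$ in (L). In both cases $\phi$ generates a law with mean one, span one and six finite moments. By Lagrange inversion, $nz_n$ is the probability that $n$ independent variables with this law sum to $n-1$. The local Edgeworth expansion \cite[Ch.~VII, Thm.~13]{Petrov} thus gives $z_n=cn^{-3/2}(1+c'/n+O(n^{-2}))$ for some real $c'$. In particular,
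\begin{equation}\label{eq:eta}
\frac{z_{n-1}}{z_n}=1+\frac3{2n}+O(n^{-2}),\qquad
\eta(m):=\frac{(m+1)z_{m+1}}{z_m}-m=-\frac12+O(m^{-1}).
\end{equation}

The \emph{composition} of a tree is the list $M=(M_1,\dots,M_k)$ of the sizes of the subtrees at the children of its root. Under $\pi_n$ it has law $\lambda_n(M)=p_kz_{M_1}\cdots z_{M_k}/z_n$. Let $M_{(1)}\ge M_{(2)}\ge\cdots$ be the ranked parts, followed by zeros. Since $M_{(1)}\ge(n-1)/k$, we have $z_{M_{(1)}}\le Ck^{3/2}z_n$, and therefore
\begin{equation}\label{eq:parts}
\lambda_n\big(M\text{ has $k$ parts},\ M_{(j)}\ge\ell\big)\le Cp_k\,k^{j+3/2}\,\ell^{-(j-1)/2},\qquad j=1,2,3,\quad \ell\ge1.
\end{equation}

A \emph{context} $\fc$ is a tree in which one leaf has been turned into an empty slot. The slot contributes neither to the size $|\fc|$ nor to the weight $w(\fc)$. Filling it with a tree $\tau$ gives a tree $\fc\circ\tau$ of weight $w(\fc)w(\tau)$, and $(\fc\circ\tau)-x=\fc\circ(\tau-x)$ whenever $\tau-x$ is defined. A \emph{bush} is a context whose slot is a child of the root, so a context is a finite sequence of bushes. The \emph{left mass} of a bush is the total size of the subtrees to the left of the slot, and the right mass is defined likewise.

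The weights of all bushes sum to $\sum kp_k=1$, so they define a random bush. Considering only roots with two children, we see that its left mass $L$ satisfies
\begin{equation}\label{eq:bushtail}
\pP(L\ge m)\ge cm^{-1/2}.
\end{equation}
Let $b_i$ and $u_i$ be the total weights of the bushes and of the contexts of size $i$. Filling the slot with a leaf, and using \eqref{eq:parts} to bound the mean degree of the root, gives
\begin{equation}\label{eq:bu}
b_i\le Ci^{-3/2},\qquad u_i\le (i+1)z_{i+1}/p_0\le C(i+1)^{-1/2}.
\end{equation}

\subsection{The local environment}

The limit of $T_n$ around a uniform site is Aldous's sin-tree \cite{Fringe}, built as follows. Let $\tau_0$ be an unconditioned Galton--Watson tree in (V), and $\tau_0=\bullet$ in (L). Call its root $o$. Put $\tau_{j}=\fb_{j}\circ\tau_{j-1}$ for independent random bushes $\fb_j$. If $x$ is a site of depth $j$ in $\tau$, then
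\[
\pP\big((\tau_j,o)=(\tau,x)\big)=\kappa w(\tau).
\]
Let $\cH$ be the real $L^2$ space of the sequence $(\tau_j,o)_{j\ge0}$, with inner product $\ip\cdot\cdot$ and norm $\|\cdot\|$. For $\xi\in\cH$ and $(\tau,x)$ as above, set
\[
\bar\xi(\tau,x)=\pE\big[\xi\mid(\tau_j,o)=(\tau,x)\big].
\]
A local function $h$ of range $r$ defines the element $h(\tau_r,o)$ of $\cH$, also denoted by $h$. Such elements are dense. For functions of a tree in $\bG_n$ and a site, we use the inner product
\[
\ip\xi\zeta_n=\pE\Big[\frac1n\sum_v\xi(T_n,v)\zeta(T_n,v)\Big]
\]
and its norm $\|\cdot\|_n$.

\begin{lemma}\label{lem:lln}
If $h$ is local, then $\frac1n\sum_vh(T_n,v)\to\ip h1$ in probability. For each $r$, the proportion of sites of $T_n$ with depth less than $r$ tends to zero in probability.
\end{lemma}

\begin{proof}
Let $N_\tau(\ft)$ count the fringe subtrees of $\ft$ that equal $\tau$. Then $N_\tau(T_n)/n\to\kappa w(\tau)$ in probability. In (V) this is in \cite{Fringe}; see also \cite[Thm.~7.12]{Janson}. In (L), put $n_j=n-j(|\tau|-1)$. Replacing one or two copies of $\tau$ by leaves gives
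\[
\pE N_\tau=\kappa w(\tau)\,n_1z_{n_1}/z_n,\qquad
\pE[N_\tau(N_\tau-1)]=(\kappa w(\tau))^2\,n_2(n_2-1)z_{n_2}/z_n,
\]
and Chebyshev's inequality applies. So the empirical law of the pairs $((T_n)_u,v)$, with $u$ the $r$th ancestor of $v$, converges pointwise to the law of $(\tau_r,o)$. The limit has mass one, so the convergence holds in total variation, in probability.
\end{proof}

\begin{defn}[Convergence to an element of $\cH$]
Let $\xi_n$ be a function of a tree in $\bG_n$ and a site, and let $\xi\in\cH$. We write $\xi_n\to\xi$ if for every $\delta>0$ there is a local $h$ with $\|\xi-h\|<\delta$ and $\limsup_n\|\xi_n-h\|_n<\delta$.
\end{defn}

In this case $\|\xi_n-h\|_n\to\|\xi-h\|$ for every local $h$, by Lemma \ref{lem:lln}, and the $\xi_n^2$ are uniformly integrable. By a diagonal argument, every $\xi\in\cH$ is the limit of some sequence. For a function $\xi$ defined on trees of all sizes, we also need the averaged norm
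\[
[\xi]_n^2:=n^{-1/2}\sum_{|\tau|\le n}w(\tau)\sum_x\xi(\tau,x)^2\ \asymp\ \sum_{m\le n}(mn)^{-1/2}\|\xi\|_m^2 .
\]
Note that $\limsup_n[\xi]_n\le C\limsup_m\|\xi\|_m$.

\begin{lemma}\label{lem:doob}
For all $\xi\in\cH$ and all local $h$, we have $\limsup_n[\bar\xi-h]_n\le C\|\xi-h\|$.
\end{lemma}

\begin{proof}
The events $\{(\tau_j,o)=(\tau,x),\ |\fb_{j+1}|>n\}$ with $|\tau|\le n$ are disjoint. By \eqref{eq:bushtail}, each has probability at least $cn^{-1/2}w(\tau)$. Doob's inequality gives
\[
[\bar\xi]_n^2\le C\,\pE\Big[\sup_j\pE[\xi\mid(\tau_j,o)]^2\Big]\le C\|\xi\|^2 .
\]
Apply this to $\xi-h$. The function $\bar h-h$ is bounded and vanishes at sites whose depth is at least the range of $h$, so $[\bar h-h]_n\to0$ by Lemma \ref{lem:lln}.
\end{proof}

\subsection{Marks}

Given $\ft$, let $U_1,U_2,\dots$ be distinct uniform sites, called \emph{marks}. We write $\pE_U$ for the average over the marks with the tree fixed. The \emph{genealogy} of a set of marks is the labeled tree formed by the marks and their most recent common ancestors. Deleting an unmarked site does not change it. The marks \emph{span} the shape $\fs$ if their genealogy is $\fs$, and $\one_\fs$ denotes the indicator of this event. By \eqref{eq:static}, a fixed number of marks in $T_n$ span some shape with probability tending to one.

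Following \cite{FPRW18}, we name each edge of a shape $\fr$ by the set $B$ of labels above it. This includes the \emph{root edge}, below the first branch point. When the marks span $\fr$, let $\ft^B$ be the largest fringe subtree of $\ft$ whose marks are exactly those with labels in $B$. For the root edge, $\ft^B=\ft$. Suppose that $\fs$ arises from $\fr$ by inserting leaf $i$ on the edge $B$, and let $B',B''$ be the children of $B$ in $\fr$. Whenever all these marks together span a shape,
\begin{equation}\label{eq:attach}
\one_\fs=\one_\fr\,\big(\one\{U_i\in\ft^B\}-\one\{U_i\in\ft^{B'}\}-\one\{U_i\in\ft^{B''}\}\big).
\end{equation}
Here and below, the terms with $B'$ and $B''$ are omitted when $\#B=1$.

\begin{lemma}[Marked subtrees]\label{lem:dom}
Let $B$ be an edge of $\fr$ other than the root edge. Let $V$ be either a mark $U_j$ with $j\in B$, or a uniform site of $T_n$ chosen independently of the marks. Then
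\begin{equation}\label{eq:dom}
\pP\big(\text{the marks span }\fr,\ (T_n^B,V)=(\tau,x)\big)\le Cn^{-1/2}w(\tau).
\end{equation}
Consequently, for all functions $\xi,\xi_n$ and every local $h$,
\begin{multline}\label{eq:transfer}
\limsup_n\pE\Big[\one_\fr\one\{V\in T_n^B\}\big(\xi(T_n^B,V)-\xi_n(T_n,V)\big)^2\Big]\\
\le C\limsup_n\big([\xi-h]_n^2+\|\xi_n-h\|_n^2\big).
\end{multline}
\end{lemma}

\begin{proof}
Let $V=U_j$, and take a label $j'$ from the sibling edge of $B$. On the event in \eqref{eq:dom} we have $T_n=\fc\circ\fb\circ\tau$, where the bush $\fb$ contains $U_{j'}$. So the probability is at most
\[
\frac{w(\tau)}{n(n-1)z_n}\sum_{i} i\,b_i\,u_{n-|\tau|-i},
\]
and the sum is bounded by \eqref{eq:bu}. For independent $V$, sum this estimate over the at most $n$ positions of $U_j$ in $\tau$ and divide by $n$.

Finally, $h(T_n^B,V)=h(T_n,V)$ unless the depth of $V$ in $T_n^B$ is less than the range of $h$. This has vanishing probability by \eqref{eq:dom} and Lemma \ref{lem:lln}. Now \eqref{eq:transfer} follows from \eqref{eq:dom} and the triangle inequality.
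\end{proof}

\begin{lemma}[Separation of scales]\label{lem:indep}
Let $A$ be a function of the genealogy of $U_1,\dots,U_k$, and let $h_1,\dots,h_k$ be local. Then
\[
\pE_U\Big[A\prod_{j}h_j(T_n,U_j)\Big]-\pE_U[A]\prod_j\ip{h_j}1\longrightarrow0\qquad\text{in }L^1 .
\]
One of the $h_j$ may be replaced by a sequence $\xi_n\to\xi$, with $\ip\xi1$ in the product.
\end{lemma}

\begin{proof}
The last sentence follows by approximation, and the case $k=1$ is Lemma \ref{lem:lln}. For $k\ge2$, replace the $h_j$ by their means one at a time. It suffices to show that the conditional mean of $Ah(T_n,U_k)$, given $T_n$ and the other marks, tends to zero in probability when $\ip h1=0$. We may assume $A=\one_\fs$. By \eqref{eq:attach}, we then need
\[
\one_\fr\,\frac1n\sum_{v\in T_n^B}h(T_n,v)\longrightarrow0
\]
in probability, for every edge $B$ of $\fr=\fs-k$. For the root edge this is Lemma \ref{lem:lln}. For any other edge, \eqref{eq:transfer} lets us replace $h(T_n,v)$ by $h(T_n^B,v)$. By \eqref{eq:dom}, the $L^1$ norm is then at most $C\sum_{m\le n}(mn)^{-1/2}\pE|\frac1m\sum_vh(T_m,v)|$, which tends to zero.
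\end{proof}

Let $F=\pE_U[A]$ with $A$ as in the lemma. Polynomials are of this form. Splitting according to whether $v$ is a mark shows that, for $\ft\in\bG_n$ and removable $v$,
\begin{equation}\label{eq:dF}
n\nabla F(\ft,v)=\partial F(\ft,v)+O(1/n),\qquad \partial F(\ft,v):=\sum_{j=1}^k\big(\pE_U[A\mid U_j=v]-F(\ft)\big).
\end{equation}
Define $G_{\fr,B}(\ft,v)=\pE_U[\one_\fr\one\{v\in\ft^B\}]$. For $\fs\in\bT_{[k]}$ with $k\ge2$, let $B_i$ be the edge of $\fs-i$ on which leaf $i$ is inserted. By \eqref{eq:attach},
\begin{equation}\label{eq:dFG}
\partial F_\fs=\sum_{i=1}^k\big(G_{\fs-i,B_i}-G_{\fs-i,B_i'}-G_{\fs-i,B_i''}-F_\fs\big)+o(1),
\end{equation}
where the error is uniformly bounded and tends to zero in $\|\cdot\|_n$.

\section{A signed version of R\'emy's algorithm}\label{sec:rule}

Deleting a uniform leaf from a uniform binary tree leaves a uniform binary tree. The next proposition is our substitute for this fact.

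\begin{prop}[Deletion weights]\label{prop:W}
There is a real function $W(\ft,v)$, vanishing at sites that are not removable, such that
\begin{enumerate}[(a)]
\item $\sum_vW(\ft,v)=|\ft|$ for every $\ft$;
\item $\frac1n\sum_{(\ft,v)\colon\ft-v=\ft'}\pi_n(\ft)W(\ft,v)=\pi_{n-1}(\ft')$ for all $n\ge2$ and $\ft'\in\bG_{n-1}$;
\item the restrictions of $W$ to the sets $\bG_n$ converge to some $W_\infty\in\cH$.
\end{enumerate}
\end{prop}

It follows that $\ip{W_\infty}1=1$ and that, for every $f$,
\begin{equation}\label{eq:levels}
\pE f(T_n)-\pE f(T_{n-1})=\ip W{\nabla f}_n .
\end{equation}

We first decide how the weight is shared among the subtrees at the root. For a composition $m$, let $\pi_m$ be the law of the tree whose root carries independent subtrees with laws $\pi_{m_1},\pi_{m_2},\dots$. Let $M$ be the composition of a tree of size $n$. For $j\ge1$, put $\pi_{M,j}=\pi_{M-e_j}$, where $e_j$ is a unit vector and a part equal to zero is erased. In (L), if this leaves a single part, we put $\pi_{M,j}=\pi_{n-1}$ instead, because the root is contracted. The index $j=0$ stands for deleting a root with one child in (V), and $\pi_{M,0}=\pi_{n-1}$. Finally, set
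\[
\Lambda_k=\frac1{p_k}\sum_{j\ge k}j^6p_j,\qquad \Delta(M)=1+M_{(2)}^{1/2}+M_{(3)} .
\]

\begin{lemma}[Weights at the root]\label{lem:root}
Let $n\ge2$. To each $M=(M_1,\dots,M_k)$ with $\lambda_n(M)>0$ one can assign real numbers $q_0(M),\dots,q_k(M)$ with sum one, where $q_0(M)=0$ unless $k=1$, such that
\begin{gather}
\sum_M\lambda_n(M)\sum_jq_j(M)\,\pi_{M,j}=\pi_{n-1},\label{eq:balance}\\
|nq_0(M)|\le C,\qquad |nq_j(M)-M_j|\le C\Lambda_k\min\{M_j,\Delta(M)\},\quad 1\le j\le k.\label{eq:qbound}
\end{gather}
\end{lemma}

\begin{proof}
We write $m$ for compositions of trees of size $n-1$, and $N$ for their common sum. Start from the proportional rule $q_0=0$, $q_j(M)=M_j/(N+1)$, which satisfies \eqref{eq:qbound}. For $n\le3$ it also satisfies \eqref{eq:balance}, as $\bG_{n-1}$ has one element. Let $n\ge4$.

A composition $m$ with $k$ parts is reached from each $m+e_i$, and from the $k+1$ ways of inserting a part $1$ into $m$. So the proportional rule gives $\pi_m$ the coefficient
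\[
\frac{z_{n-1}}{(N+1)z_n}\,\lambda_{n-1}(m)\big(N+g(m)\big),\qquad g(m):=\sum_{i=1}^k\eta(m_i)+\frac{(k+1)p_0p_{k+1}}{p_k}.
\]
In (L) it also contributes a multiple of $\pi_{n-1}$ directly. Let $g_*$ be a constant, to be chosen in Case (C). The left side of \eqref{eq:balance} is then a multiple of $\pi_{n-1}$ plus $\sum_m\mathrm{err}(m)\pi_m$, where
\[
\mathrm{err}(m)=\beta_n\lambda_{n-1}(m)(g(m)-g_*),\qquad \beta_n=\frac{z_{n-1}}{(N+1)z_n}\le\frac Cn .
\]
Note that $p_k|g(m)-g_*|\le Ck(p_k+p_{k+1})$.

We remove these errors by \emph{transfers}. If $M=m+e_i$, then raising $q_j(M)$ and lowering $q_i(M)$, each by $x/\lambda_n(M)$, moves the coefficient $x$ from $\pi_m$ to $\pi_{M,j}$. Call $m$ \emph{thin} if it is $(N)$ in (V), or one of $(N-1,1)$ and $(1,N-1)$ in (L). In each $m$, flag a largest part, with index $i$, and a second largest part if there is one, breaking ties from the left. Carry $\mathrm{err}(m)$ along the following sequence of transfers. Each adds one to the largest part. It subtracts one from the rightmost unflagged part or, if none remains, from the second flagged part. Once the composition is thin, a last transfer moves the coefficient to $\pi_{n-1}$. This uses $j=0$ in (V), and the part equal to $1$ in (L).

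All compositions along the way have positive weight, since the support of $p$ has no gaps above $k_0$. At the end, the left side of \eqref{eq:balance} is a multiple of $\pi_{n-1}$ with total mass one. So \eqref{eq:balance} holds. To prove \eqref{eq:qbound}, we bound the net effect of the transfers at a given $M$.

\smallskip\noindent\textbf{Case (A): last transfers.} Here $\lambda_n(M)\ge c$, and $\sum_m|\mathrm{err}(m)|\le C/n$ by \eqref{eq:parts}. So each $nq_j(M)$ changes by at most $C$.

\smallskip\noindent\textbf{Case (B): $M$ has $k\ge3$ parts.} The receiving part $M_i$ is the unique largest part. There are at most $k$ choices for the second flagged part. Each determines the index $j$ of the part being reduced, and $M_j\le M_{(3)}$. Fix such a choice. Any $m$ whose error passes through this transfer is obtained from $M$ as follows. Replace $M_j$ by some $\ell\ge M_j$, insert $k'-k\ge0$ further parts to its right, and adjust the largest part to get the sum $N$. Only flagged parts lie to the right of $M_j$, so the new parts can be positioned in at most $(k')^2$ ways. The adjusted part is still a largest one, so its factor in $\lambda_{n-1}(m)$ is at most $C(k')^{3/2}z_{M_i}$. Summing over the values of the new parts, we get
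\[
\frac{n\sum_m|\mathrm{err}(m)|}{\lambda_n(M)}\le C\sum_{k'\ge k}(k')^{9/2}\,\frac{p_{k'}+p_{k'+1}}{p_k}\sum_{\ell\ge M_j}\frac{z_\ell}{z_{M_j}}\le \frac{C\Lambda_kM_j}{k}.
\]
Adding the at most $k$ choices gives \eqref{eq:qbound} for all parts of $M$.

\smallskip\noindent\textbf{Case (C): $M$ has two parts, and the transfer is not a last one.} Let $\ell\le N/2$ be the smaller part, so that $\lambda_n(M)\ge c\ell^{-3/2}$. The error of $m$ passes through $M$ exactly when $m_{(2)}\ge\ell$ and the two flagged parts of $m$ are in the same order as in $M$. We claim that, summing over these $m$,
\begin{equation}\label{eq:cancel}
\Big|\sum_m\lambda_{n-1}(m)(g(m)-g_*)\Big|\le C/\ell .
\end{equation}
Then each $nq_j(M)$ changes by at most $C\ell^{1/2}$, as required.

The \emph{pattern} $y$ of $m$ records its number $k$ of parts, the pair of flagged positions, and the unflagged parts $y_1,\dots,y_{k-2}$. Set
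\[
|y|=\sum_iy_i,\qquad\omega(y)=p_k\prod_iz_{y_i},\qquad g_0(y)=-1+\sum_i\eta(y_i)+\frac{(k+1)p_0p_{k+1}}{p_k}.
\]
The measure $\omega$ on the set of all patterns is finite and does not depend on $n$. We choose $g_*$ so that $\sum_y\omega(y)(g_0(y)-g_*)=0$.

By \eqref{eq:eta}, $g(m)=g_0(y)+O(1/\ell)$ for the $m$ in \eqref{eq:cancel}. Those with pattern $y$ have total probability $\omega(y)S(y)$, where $S(y)=\sum_jz_jz_{N-j-|y|}/z_{n-1}$ and $j$ runs over the possible values of the second flagged part. We always have $S(y)\le Ck^{3/2}\ell^{-1/2}$. If $|y|<\ell/2$, then $j$ runs from $\ell$ to $(N-|y|)/2$, except perhaps for one tied value. Compare $S(y)$ in this case with
\[
S_*=\sum_{\ell\le j\le N/2}z_jz_{N-j}/z_{n-1}\le C\ell^{-1/2}.
\]
The two ranges differ in $O(1+|y|)$ terms of size $O(\ell^{-3/2})$, and the common terms agree up to a factor $1+O(|y|/N)$. Hence, for all $y$,
\[
|S(y)-S_*|\le Ck^{3/2}\ell^{-1/2}\min\{1,(1+|y|)/\ell\}.
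\]
By the choice of $g_*$, the sum in \eqref{eq:cancel} equals
\[
\sum_y\omega(y)(g_0(y)-g_*)(S(y)-S_*)+O(\ell^{-3/2}).
\]
Since $\sum_iz_i\min\{1,i/\ell\}\le C\ell^{-1/2}$, this is at most $C\ell^{-1}\sum_kk^{11/2}(p_k+p_{k+1})$ in absolute value. This proves \eqref{eq:cancel}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}]
Put $W=1$ on $\bullet$. Let $\ft\in\bG_n$ have composition $M$ and subtrees $\ft_1,\dots,\ft_k$ at the root. For a site $v$ of $\ft_j$, define
\[
W(\ft,v)=\gamma_j(M)W(\ft_j,v),\qquad \gamma_j(M)=nq_j(M)/M_j .
\]
In (V), give the root the value $nq_0(M)$. Then (a) and (b) follow from Lemma \ref{lem:root} by induction.

For (c), note that $|\gamma_j-1|\le C\Lambda_k$ and $\sum_jM_j|\gamma_j-1|\le Ck\Lambda_k\Delta$. By \eqref{eq:parts} and \eqref{eq:H},
\begin{multline}\label{eq:onestep}
\sum_M\lambda_n(M)\sum_{j\ge1}\frac{M_j}n\Big((1+|\gamma_j(M)-1|)^2-1\Big)\\
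\le\frac{C\log n}n\sum_kp_kk^{11/2}\Lambda_k^2\le\frac{C\log n}n.
\end{multline}
Follow the path from the root of $T_n$ to a uniform site $V$, revealing compositions as we go. Given what has been revealed, if the current fringe subtree has size $m$, then it has law $\pi_m$ and $V$ is uniform in it. For $m\ge4$, the next size is at most $m/2$ with probability at least $cm^{-1/2}$, as one sees from compositions with two parts. So the expected number of steps from sizes in $[m,2m)$ is at most $C\sqrt m$, whatever the starting size.

Fix a large $K$. For the steps from sizes greater than $K$, let $\gamma^{(1)},\gamma^{(2)},\dots$ be the factors met, and put
\[
Y_i=(1+|\gamma^{(i)}-1|)^2-1,\qquad\Gamma=\prod_i\gamma^{(i)},\qquad\Pi=\prod_i(1+Y_i).
\]
Sum \eqref{eq:onestep} over dyadic ranges of sizes. At every stage, the conditional mean of the sum of the remaining $Y_i$ is at most $\delta_K:=CK^{-1/4}$. Expanding the product, as in Khas'minskii's lemma, gives $\pE\Pi\le\sum_{r\ge0}\delta_K^r$. Also $\Gamma^2\le\Pi$ and $(\Gamma-1)^2\le\Pi-1$.

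Let $W_K(\ft,v)=W(\ft_u,v)$, where $\ft_u$ is the largest fringe subtree of size at most $K$ that contains $v$, and let $W_K(\ft,v)=0$ if $|\ft_v|>K$. This function is local. At $(T_n,V)$ we have $W=\Gamma W_K$ if $|(T_n)_V|\le K$, and $|W|\le C|\Gamma|$ otherwise. Using one fixed $K$ with $\delta_K\le1/2$ shows that $\sup_n\|W\|_n<\infty$. Next, condition on the path until the size first drops to $K$ or below. For all large $K$ this gives
\[
\|W-W_K\|_n^2\le \pE[\Pi-1]\,\sup_m\|W\|_m^2+C\,\pE[\Pi-1]+C\,\pP\big(|(T_n)_V|>K\big).
\]
The last probability tends to $\pP(|\tau_0|>K)$. Hence $\lim_K\limsup_n\|W-W_K\|_n=0$. By Lemma \ref{lem:lln}, the sequence $(W_K)$ is Cauchy in $\cH$, and its limit satisfies (c).
\end{proof}

\section{Closed forms and correctors}\label{sec:forms}

\begin{defn}[Closed forms]
An element $\xi\in\cH$ is \emph{closed} if there is a function $\chi$ on finite trees, called its \emph{potential}, with $\chi(\bullet)=0$ and $\bar\xi(\tau,x)=\nabla\chi(\tau,x)$ whenever $|\tau|\ge2$. Its \emph{slope} is $\ip\xi{W_\infty}$.
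\end{defn}

A closed form vanishes when $o$ is not removable. Each $\chi(\tau)$ is a finite sum of values of $\bar\xi$, and these are continuous in $\xi$. So the closed forms make up a closed subspace of $\cH$. The indicator $\one_R$ of removable sites is closed, with potential $|\tau|-1$ and slope one. We define
\begin{equation}\label{eq:D}
D=\min\big\{\ip{a\xi}\xi\colon\ \xi\text{ is closed and has slope one}\big\}.
\end{equation}
The minimum is attained at a unique $\xi_*$, and $a_0\|W_\infty\|^{-2}\le D\le\ip a1\le1$. Varying $\xi_*$ by closed forms of slope zero shows that
\begin{equation}\label{eq:EL}
a\xi_*-DW_\infty\quad\text{is orthogonal to every closed form.}
\end{equation}
The next lemma shows, in particular, that the slope and $D$ do not depend on the choice of $W$ in Proposition \ref{prop:W}.

\begin{lemma}\label{lem:slope}
If $\xi$ is closed with potential $\chi$, then $\chi(T_n)/n\to\ip\xi{W_\infty}$ in probability.
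\end{lemma}

\begin{proof}
After subtracting a multiple of $\one_R$, we may assume that the slope is zero. Let $\varphi(x)=x^2/(1+x^2)$, and let $h$ be local. By Taylor's formula, when $|\ft|\ge2$,
\[
\big|n\nabla\big(\varphi(\chi/n)\big)(\ft,v)-\varphi'(\chi(\ft)/n)\,h(\ft,v)\big|\le|\bar\xi-h|(\ft,v)+\|h\|_\infty^2/n .
\]
Sum \eqref{eq:levels} for $f=\varphi(\chi/n)$ over the sizes $2,\dots,n$. This gives
\[
\pE\varphi\Big(\frac{\chi(T_n)}n\Big)\le\frac1n\sum_{m=2}^n\Big(\pE\Big|\frac1m\sum_v(Wh)(T_m,v)\Big|+\|W\|_m\|\bar\xi-h\|_m\Big)+O(1/n).
\]
The first term in the sum tends to $|\ip{W_\infty}h|\le C\|\xi-h\|$ as $m\to\infty$. The average of the second is at most $C[\bar\xi-h]_n$. By Lemma \ref{lem:doob}, the upper limit of the left side is at most $C\|\xi-h\|$, which can be made arbitrarily small.
\end{proof}

For the Aldous chain we may take $W=1$, by R\'emy's algorithm. Then \eqref{eq:D} gives $D=1$. For Cayley trees, let $N_\bullet$ count the leaves. The local function $\zeta=\nabla N_\bullet-e^{-1}\one_R$ is closed, and has slope zero by Lemma \ref{lem:slope}. Now $\nabla N_\bullet$ is the indicator of a leaf with a sibling, so $\ip{\one_R}\zeta=e^{-1}(1-e^{-1})-2e^{-2}\neq0$. Hence $\one_R$ is not the minimizer, and $D<2/e$.

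We next show that a uniformly small change to a polynomial can alter its gradient by any closed form of slope zero.

\begin{prop}[Correctors]\label{prop:corr}
Let $\zeta$ be closed with slope zero, let $\zeta_n\to\zeta$, and let $F$ be a polynomial. There are functions $X_n$ on $\bG_n\cup\bG_{n-1}$ such that
\[
\|X_n\|_\infty\to0\qquad\text{and}\qquad\|n\nabla X_n-\zeta_n\,\partial F\|_n\to0 .
\]
\end{prop}

\begin{proof}
Call a bounded function $G(\ft,v)$ \emph{correctable} if the conclusion holds with $G$ in place of $\partial F$. Correctable functions form a vector space. It is stable under multiplication by a polynomial $F'$, because
\[
n\nabla(F'X_n)=F'\,n\nabla X_n+X_n(\ft-v)\,n\nabla F'
\]
and $n\nabla F'$ is bounded. Moreover, $G$ is correctable if there are uniformly bounded correctable $G_l$ with $\lim_l\limsup_n\|G-G_l\|_n=0$. This follows from the uniform integrability of $\zeta_n^2$ and a diagonal argument.

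We first show that $G_{\fr,B}$ is correctable when $B$ is not the root edge. Let $\chi$ be the potential of $\zeta$. Fix $\delta>0$, let $\chi_n=(-\delta n)\vee(\chi\wedge\delta n)$, and define
\[
X(\ft)=\frac1n\,\pE_U\big[\one_\fr\,\chi_n(\ft^B)\big],\qquad\ft\in\bG_n\cup\bG_{n-1}.
\]
Then $|X|\le\delta$. If $v$ is removable and unmarked, then $(\ft-v)^B$ equals $\ft^B-v$ when $v\in\ft^B$, and $\ft^B$ otherwise. A given site is marked with probability $O(1/n)$, so
\[
n\nabla X(\ft,v)=\pE_U\big[\one_\fr\one\{v\in\ft^B,\ v\text{ unmarked}\}\,\nabla\chi_n(\ft^B,v)\big]+O(\delta).
\]
By Jensen's inequality and \eqref{eq:transfer}, for every local $h$,
\begin{equation}\label{eq:corr}
\limsup_n\|n\nabla X-\zeta_nG_{\fr,B}\|_n\le C\delta+C\|\zeta-h\|+C\limsup_n[\nabla\chi_n-h]_n .
\end{equation}
Truncation is $1$-Lipschitz, so for $|\tau|\ge2$,
\[
|\nabla\chi_n-h|(\tau,x)\le|\bar\zeta-h|(\tau,x)+\|h\|_\infty\one\{|\chi(\tau)|>\delta n-\|h\|_\infty\}.
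\]
By Lemma \ref{lem:slope}, $\max_{m\le n}\pP(|\chi(T_m)|>\delta n/2)\to0$. The tree $\bullet$ contributes $o(1)$ to the averaged norm. So Lemma \ref{lem:doob} bounds the last term of \eqref{eq:corr} by $C\|\zeta-h\|$. As $h$ is arbitrary, the left side of \eqref{eq:corr} is at most $C\delta$. Letting $\delta$ tend to zero slowly with $n$ shows that $G_{\fr,B}$ is correctable.

For $l\ge2$, let $G_l=\sum_{\fr\in\bT_{[l]}}(G_{\fr,B'}+G_{\fr,B''})$, where $B',B''$ are the children of the root edge of $\fr$. Then $0\le G_l\le1$. Up to $o(1)$, the mean of $1-G_l$ is the probability that $U_{l+1}$ attaches to the root edge of the shape spanned by $U_1,\dots,U_l$. By exchangeability this is at most $1/(l+1)$. Hence the constant $1$ is correctable, and so is every polynomial. This covers $G_{\fr,B}=F_\fr$ for the root edge $B$. Now apply \eqref{eq:dFG}.
\end{proof}

\section{Convergence of the semigroups}\label{sec:semigroup}

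Call a sequence of functions $f=f_n$ on $\bG_n\cup\bG_{n-1}$ \emph{admissible} if $\|f_n\|_\infty$ and $\|n\nabla f_n\|_n$ are bounded in $n$. In the next two propositions, $f$ is admissible and $F$ is a polynomial.

\begin{prop}[Integration by parts]\label{prop:ibp}
$\ip{n\nabla f}{W\partial F}_n=-\frac12\pE[f\,\cL F(T_n)]+o(1)$.
\end{prop}

\begin{prop}[Limits of gradients are closed]\label{prop:closed}
If $\xi_n\to\xi$ and $\xi$ is orthogonal to every closed form, then $\ip{n\nabla f}{\xi_n\partial F}_n\to0$.
\end{prop}

We first deduce Theorem \ref{thm:semigroup}, and then prove the two propositions.

\begin{proof}[Proof of Theorem \ref{thm:semigroup}]
Put $Q_n=n^2(I-P_n)$. Extend a function $f$ on $\bG_n$ to $\bG_{n-1}$ by taking its mean after an up-move. Then $Q_nf(\ft)=\sum_va(\ft,v)\,n\nabla f(\ft,v)$. For each $\ft'\in\bG_{n-1}$, the sum of $\pi_n(\ft)a(\ft,v)\nabla f(\ft,v)$ over the pairs with $\ft-v=\ft'$ is zero. Hence, for every function $X$ on $\bG_n\cup\bG_{n-1}$,
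\begin{equation}\label{eq:form}
\pE[X\,Q_nf(T_n)]=\ip{n\nabla f}{a\,n\nabla X}_n .
\end{equation}
The up-move average minimizes $\ip{\nabla f}{a\nabla f}_n$ among all extensions of $f$. Comparing with the extension by zero shows that the self-adjoint operator $Q_n$ has its spectrum in $[0,n^2]$.

We may assume $\cL F=-\theta F$, where $\theta\ge0$. Take any functions $g_n$ on $\bG_n$ with $|g_n|\le1$, and let $f=(I+Q_n)^{-1}g_n$. Then $|f|\le1$ and $|Q_nf|\le2$, so $f$ is admissible by \eqref{eq:form}. Choose $\zeta_n\to\xi_*-\one_R$, and let $X_n$ be given by Proposition \ref{prop:corr}. Then
\begin{align*}
\pE[F\,Q_nf(T_n)]&=\pE[(F+X_n)\,Q_nf(T_n)]+o(1)\\
&=\ip{n\nabla f}{a(1+\zeta_n)\partial F}_n+o(1)&&\text{by \eqref{eq:form} and \eqref{eq:dF}}\\
&=D\ip{n\nabla f}{W\partial F}_n+o(1)&&\text{by \eqref{eq:EL} and Proposition \ref{prop:closed}}\\
&=\tfrac12D\theta\,\pE[Ff(T_n)]+o(1)&&\text{by Proposition \ref{prop:ibp}.}
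\end{align*}
Since $Q_nf=g_n-f$, this says that $\pE[g_nR_n(T_n)]\to0$, where
\[
R_n=F-(1+D\theta/2)(I+Q_n)^{-1}F .
\]
Choosing $g_n=\operatorname{sign}R_n$ shows that $R_n\to0$ in $L^1(\pi_n)$. As $R_n$ is bounded, this also holds in $L^2(\pi_n)$. So the spectral measure of $F$ for $Q_n$ gives vanishing mass to the complement of every neighborhood of $D\theta/2$. The functions $(1-x/n^2)^{j_n}$ and $e^{-j_nx/n^2}$ are bounded by one on $[0,n^2]$ and converge locally uniformly to $e^{-2tx}$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ibp}]
Fix a shape $\fr$ with $l$ leaves and an edge $B$ with $\#B=b$. Put $G=G_{\fr,B}$, and let $Y(\ft)=Y_{\fr,B}(\ft)=\pE_U[\one_\fr|\ft^B|]/|\ft|$ be the average of $G(\ft,\cdot)$. We claim that
\begin{equation}\label{eq:ibp}
\ip{n\nabla f}{W(G-Y)}_n=\pE\Big[f\cdot\big((l-\tfrac12)Y-(b-\tfrac12)F_\fr\big)(T_n)\Big]+o(1).
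\end{equation}
The idea is to use the deletion weights of the subtree $T_n^B$, whose two marginals are known exactly. By \eqref{eq:transfer}, Proposition \ref{prop:W}(c) and the Cauchy--Schwarz inequality,
\[
\ip{n\nabla f}{WG}_n=\pE\Big[\one_\fr\sum_{v\in T_n^B\text{ unmarked}}W(T_n^B,v)\big(f(T_n)-f(T_n-v)\big)\Big]+o(1).
\]
For the root edge, no replacement is needed. Write the expectation as $S_+-S_-$, according to the two values of $f$.

By Proposition \ref{prop:W}(a), the weights in the sum add up to $|T_n^B|-\sum_{j\in B}W(T_n^B,U_j)$. By Lemmas \ref{lem:dom} and \ref{lem:indep}, $\pE_U[\one_\fr W(T_n^B,U_j)]=F_\fr(T_n)+o(1)$ in $L^1$. Hence
\[
S_+=\pE\big[f\cdot(nY-bF_\fr)(T_n)\big]+o(1).
\]

To compute $S_-$, fix $\ft'=T_n-v$ together with its marks, and let $m$ be the size of $\tau'=(\ft')^B$. The possible pairs $(T_n,v)$ correspond bijectively to the pairs $(\tau,v)$ with $\tau-v=\tau'$, by substituting $\tau$ for $\tau'$. Proposition \ref{prop:W}(b) gives
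\[
\sum_{(\tau,v)\colon\tau-v=\tau'}w(\tau)W(\tau,v)=(m+\eta(m))\,w(\tau').
\]
A given choice of $l$ marks is $(n-l)/n$ times as likely in a tree of size $n$ as in one of size $n-1$. Therefore
\begin{align*}
S_-&=\frac{z_{n-1}}{z_n}\,\frac{n-l}n\;\pE\Big[f(T_{n-1})\one_\fr\big(|T_{n-1}^B|+\eta(|T_{n-1}^B|)\big)\Big]\\
&=\pE\Big[f\cdot\big((n+\tfrac12-l)Y-\tfrac12F_\fr\big)(T_{n-1})\Big]+o(1).
\end{align*}
Here we used \eqref{eq:eta}, and the fact that $|T_{n-1}^B|\to\infty$ in probability, by \eqref{eq:dom}.

Let $\widetilde Y=\pE_U[\one_\fr\one\{U_{l+1}\in\ft^B\}]$, the average of a function of the genealogy of $l+1$ marks. Then $Y=\widetilde Y+(bF_\fr-l\widetilde Y)/|\ft|$, so $n\nabla Y=\partial\widetilde Y+O(1/n)$ at removable sites. By \eqref{eq:levels}, the means of $fY$ and $fF_\fr$ change by $O(1/n)$ from size $n-1$ to size $n$. Hence
\[
S_+-S_-=\ip W{n\nabla(fY)}_n+\pE\Big[f\cdot\big((l-\tfrac12)Y-(b-\tfrac12)F_\fr\big)(T_n)\Big]+o(1).
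\]
Since $\nabla(fY)=Y\nabla f+f\nabla Y-\nabla f\,\nabla Y$, the first term on the right is
\[
\ip{n\nabla f}{WY}_n+\ip W{f\,\partial\widetilde Y}_n+O(1/n).
\]
Lemma \ref{lem:indep} gives $\frac1n\sum_v(W\partial\widetilde Y)(T_n,v)\to0$ in $L^1$. This proves \eqref{eq:ibp}.

Now let $F=F_\fs$, where $\fs$ has $k\ge2$ leaves. By \eqref{eq:attach}, for each $i$,
\[
Y_{\fs-i,B_i}-Y_{\fs-i,B_i'}-Y_{\fs-i,B_i''}=F_\fs+o(1)\qquad\text{in probability.}
\]
So \eqref{eq:dFG} writes $\partial F_\fs$ as a signed sum of functions $G-Y$, up to a bounded error that vanishes in probability. The error is negligible because $W^2$ is uniformly integrable. Apply \eqref{eq:ibp} with $l=k-1$. For each $i$, the signed sum of the numbers $b-\frac12$ is $\frac12$, whether or not $B_i$ has children. We obtain
\[
\ip{n\nabla f}{W\partial F_\fs}_n=\sum_{i=1}^k\pE\Big[f\cdot\big((k-\tfrac32)F_\fs-\tfrac12F_{\fs-i}\big)(T_n)\Big]+o(1),
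\]
which is the assertion, by \eqref{eq:L}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:closed}]
We may take $F=F_\fs$ with $\fs\in\bT_{[k]}$. For local $h$ we have $\limsup_n|\ip{n\nabla f}{h\,\partial F}_n|\le C\|h\|$, where $C$ now also depends on the sequence $f$. As $\cH$ is separable, every subsequence has a further subsequence along which
\[
\ip{n\nabla f}{h\,\partial F}_n\longrightarrow\ip\zeta h\qquad\text{for all local }h,
\]
for some $\zeta\in\cH$. Along it, $\ip{n\nabla f}{\xi_n\partial F}_n\to\ip\zeta\xi$. So it suffices to show that $\zeta$ is closed.

Take marks $U_0,\dots,U_k$, and let $A=\sum_{i=1}^k(\one_\fs^{(i)}-\one_\fs)$, where $\one_\fs^{(i)}$ is $\one_\fs$ with $U_0$ used in place of $U_i$. Then $\pE_U[A]=0$ on every tree. For a context $\fc$, let $\psi(\fc)$ be the mean of $A$ in the tree $\fc\circ\bullet$, given that $U_0$ is the leaf in the slot. Fix a tree $\tau$. If $\ft=\fc\circ\tau$ has size $n$ and $x$ is a site of $\tau$, then
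\begin{equation}\label{eq:psi}
\psi(\fc)=\pE_U[A\mid U_0=x]+O(1/n)=\partial F(\ft,x)+O(1/n),
\end{equation}
because the other marks avoid $\tau$ with probability $1-O(1/n)$. Define
\begin{gather*}
H_\tau(\ft)=\frac1{w(\tau)}\sum_{\fc\colon\fc\circ\tau=\ft}\psi(\fc),\\
\Phi_n(\tau)=\pE[fH_\tau(T_n)],\qquad\Phi_n'(\tau)=\frac{z_{n-1}}{z_n}\pE[fH_\tau(T_{n-1})].
\end{gather*}
Suppose that $\tau-x$ is defined, and let $h(\ft,v)$ indicate that $v$ is the site $x$ of a fringe copy of $\tau$. Then $\ip\zeta h=\kappa w(\tau)\bar\zeta(\tau,x)$. On the other hand, by \eqref{eq:psi},
\begin{align*}
\ip{n\nabla f}{h\,\partial F}_n&=\frac{w(\tau)}{z_n}\sum_{|\fc|=n-|\tau|}w(\fc)\psi(\fc)\big(f(\fc\circ\tau)-f(\fc\circ(\tau-x))\big)+o(1)\\
&=w(\tau)\big(\Phi_n(\tau)-\Phi_n'(\tau-x)\big)+o(1).
\end{align*}
We will show that
\begin{equation}\label{eq:PhiPhi}
\Phi_n(\tau)-\Phi_n'(\tau)\to0\qquad\text{for every }\tau .
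\end{equation}
Then $\kappa\bar\zeta(\tau,x)=\lim_n(\Phi_n(\tau)-\Phi_n(\tau-x))$ along the subsequence. By induction on $|\tau|$, the limit $\chi(\tau)=\kappa^{-1}\lim_n(\Phi_n(\tau)-\Phi_n(\bullet))$ exists. Like $\nabla f$, the form $\zeta$ vanishes at sites that are not removable. So $\chi$ is a potential for $\zeta$.

To prove \eqref{eq:PhiPhi}, let $I_\tau(\ft,v)$ equal $1/w(\tau)$ if $v$ is the first site, in depth-first order, of a fringe copy of $\tau$, and $0$ otherwise. Let $J_\tau=\nabla N_\tau/w(\tau)$. Both functions are local. By \eqref{eq:psi},
\[
H_\tau(\ft)/n=\pE_U[A\,I_\tau(\ft,U_0)]+O(1/n).
\]
This is bounded, and it tends to zero in probability under $\pi_n$ by Lemma \ref{lem:indep}.

Next consider $\nabla H_\tau(\ft,v)$ for removable $v$. Each copy of $\tau$ that does not contain $v$ survives the deletion. Its value of $\psi$ changes as in \eqref{eq:dF}, applied to the marks $U_1,\dots,U_k$. Apart from these, at most one copy is destroyed and at most one is created. Each of them lies, together with $v$, in a fringe subtree of $\ft$ of size at most $|\tau|+1$, so its value of $\psi$ is $\pE_U[A\mid U_0=v]+O(1/n)$. Thus
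\begin{multline*}
\nabla H_\tau(\ft,v)=\sum_{j=1}^k\Big(\pE_U[A\,I_\tau(\ft,U_0)\mid U_j=v]-\pE_U[A\,I_\tau(\ft,U_0)]\Big)\\
+J_\tau(\ft,v)\,\pE_U[A\mid U_0=v]+O(1/n).
\end{multline*}
In particular, $\nabla H_\tau$ is bounded. Since $\pE_U[A]=0$, Lemma \ref{lem:indep} shows that $\frac1n\sum_v(W\nabla H_\tau)(T_n,v)\to0$ in $L^1$. By \eqref{eq:levels},
\[
\pE[fH_\tau(T_n)]-\pE[fH_\tau(T_{n-1})]=\ip{n\nabla f}{WH_\tau/n}_n+\ip W{f\nabla H_\tau}_n+O(1/n).
\]
We have just seen that the second term tends to zero. So does the first, by the uniform integrability of $W^2$. Finally, $z_{n-1}/z_n=1+O(1/n)$ and $\pE|H_\tau(T_{n-1})|=o(n)$. This proves \eqref{eq:PhiPhi}.
\end{proof}

\section{Tightness and proof of Theorem \ref{thm:main}}\label{sec:tight}

\subsection{Recovering distances from masses}

One step can change a rescaled distance by order $n^{-1/2}$, which is too much for a direct martingale estimate over $n^2$ steps. We therefore approximate depths by functions of subtree sizes. This is a quantitative form of the idea, used in \cite{FPRW23}, that lengths can be read from the masses along a spine.

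Let $m\le n$ be a power of two, and put $\varepsilon=m/n$. With $L$ as in \eqref{eq:bushtail}, we have $\mu_m:=\pE[L\wedge m]\ge c\sqrt m$. For a vertex $u$, let $L_1,\dots,L_{\dep(u)}$ be the left masses of the bushes along the path from the root to $u$, and set
\[
d_m(u)=\mu_m^{-1}\sum_j(L_j\wedge m)\le C\varepsilon^{-1/2}\sqrt n .
\]
Define $d_m'(u)$ in the same way from the right masses.

\begin{lemma}\label{lem:depth}
Outside an event of probability at most $C\exp(-c\varepsilon^{-1/8})$, every vertex $u$ of $T_n$ satisfies
\[
|d_m(u)-\dep(u)|+|d_m'(u)-\dep(u)|\le C\varepsilon^{1/8}\sqrt n .
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $d_m$. Call a context \emph{bad} if $|d_m-\dep|>\varepsilon^{1/8}\sqrt n$ at its slot, but at no earlier vertex on the path to the slot. If $|\fc|\le n-m$, then $T_n$ has the form $\fc\circ\tau$ with probability $w(\fc)z_{n-|\fc|}/z_n\le C\varepsilon^{-3/2}w(\fc)$.

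The total weight of the bad contexts of size at most $n$ is the probability that an i.i.d.\ sequence of bushes begins with one of them. Put $\ell=\lceil\varepsilon^{-1/8}\sqrt n\rceil$. By \eqref{eq:bushtail}, the first $\ell$ bushes have total size at most $n$ with probability at most $\exp(-c\varepsilon^{-1/8})$. The variables $(L_j\wedge m)/\mu_m$ have mean one and are bounded by $C\sqrt m$, so their variance is at most $C\sqrt m$. By Bernstein's maximal inequality, one of their first $\ell$ centered partial sums exceeds $\varepsilon^{1/8}\sqrt n$ in absolute value with probability at most $2\exp(-c\varepsilon^{-1/8})$. So, outside an event of probability at most $C\varepsilon^{-3/2}\exp(-c\varepsilon^{-1/8})$,
\begin{equation}\label{eq:big}
|d_m(u)-\dep(u)|\le\varepsilon^{1/8}\sqrt n\qquad\text{whenever }|(T_n)_u|\ge m .
\end{equation}

After changing $c$ and $C$, we may assume \eqref{eq:big} for all powers of two $m'\le m$ at once, with $m'/n$ in place of $\varepsilon$. Consider the vertices on one ancestral line whose fringe subtrees have size in $[m',2m')$. Their values of $d_{m'}$ differ by at most $m'/\mu_{m'}\le C\sqrt{m'}$. So there are at most $C(m'/n)^{1/8}\sqrt n$ of them. Summing over $m'$, each ancestral line has at most $C\varepsilon^{1/8}\sqrt n$ vertices whose fringe subtrees have size less than $m$. These vertices add at most $2m/\mu_m\le C\sqrt m$ to $d_m$. The lemma now follows from \eqref{eq:big}.
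\end{proof}

\begin{prop}\label{prop:tight}
The rescaled chains in Theorem \ref{thm:main} are tight, and every limit point has continuous paths.
\end{prop}

\begin{proof}
List the sites of $\ft\in\bG_n$ in depth-first order as $v_1,\dots,v_n$, and put $H(\ft,i)=\dep(v_i)/\sqrt n$. On the good event of Lemma \ref{lem:depth} we have $\max_iH(T_n,i)\le C\varepsilon^{-1/2}$, and always $H\le\sqrt n$. So every moment of $\max_iH(T_n,i)$ is bounded in $n$.

Suppose $0<i'-i\le m$, and let $u$ be the most recent common ancestor of $v_i$ and $v_{i'}$. Apart from the bush at $u$, the left masses along the path from $u$ to $v_{i'}$ count only sites listed between $v_i$ and $v_{i'}$. The same holds for the right masses along the path from $u$ to $v_i$. So $d_m(v_{i'})-d_m(u)$ and $d_m'(v_i)-d_m'(u)$ are at most $2m/\mu_m$. On the good event, therefore,
\begin{equation}\label{eq:close}
\operatorname{dist}(v_i,v_{i'})\le C\varepsilon^{1/8}\sqrt n\qquad\text{whenever }|i-i'|\le m .
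\end{equation}
It follows that, for every $q\ge2$,
\begin{equation}\label{eq:space}
\|H(T_n,i)-H(T_n,i')\|_{L^q}\le C_q(|i-i'|/n)^{1/8}.
\end{equation}

For increments in time, fix a set $J$ of $m$ consecutive indices that contains $i$, and put
\[
K(\ft)=\frac1{m\sqrt n}\sum_{i'\in J}d_m(v_{i'}).
\]
By Lemma \ref{lem:depth} and \eqref{eq:close}, $\|K(T_n)-H(T_n,i)\|_{L^q}\le C_q\varepsilon^{1/8}$. One step of the chain changes the set $\{v_{i'}\colon i'\in J\}$ by a bounded number of sites. It changes $d_m$ by at most $2/\mu_m$ at each site that is not moved. So it changes $K$ by at most $C\varepsilon^{-3/2}/n$.

We use the forward-backward martingale decomposition of \cite{LZ}, in its discrete form \cite{NPSS}. Write $K_j=K(T_n(j))$ and $g_j=(P_nK-K)(T_n(j))$. Then
\[
2(K_N-K_0)=\sum_{j=0}^{N-1}(K_{j+1}-K_j-g_j)-\sum_{j=1}^N(K_{j-1}-K_j-g_j)+g_0-g_N .
\]
The first sum is a martingale. By reversibility, the second is a martingale in reversed time. Azuma's inequality gives $\|K_N-K_0\|_{L^q}\le C_q\varepsilon^{-3/2}\sqrt N/n$. For $1\le N\le n^2$, choose $\varepsilon\asymp(N/n^2)^{1/4}$ to get
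\begin{equation}\label{eq:time}
\|H(T_n(N),i)-H(T_n(0),i)\|_{L^q}\le C_q(N/n^2)^{1/32}.
\end{equation}

Place the value $H(T_n(j),i)$ at the point $\big(j/(2n^2),(i-1)/(n-1)\big)$, and interpolate bilinearly. By \eqref{eq:space}, \eqref{eq:time}, stationarity and Kolmogorov's criterion, these random fields are tight in $C([0,\infty)\times[0,1])$.

It remains to pass from heights to trees. Use Lemma \ref{lem:depth} with $m=1$ and a union bound over $O(n^2)$ steps. With probability tending to one, at all these steps, consecutive sites are within $Cn^{3/8}$ of each other. The site $v_1$ is also within $Cn^{3/8}$ of the root, since $d_1(v_1)=0$. Every vertex is a site or the most recent common ancestor of two consecutive sites. Moreover, the depth of the most recent common ancestor of $v_i$ and $v_{i'}$ is the minimum of the corresponding depths for consecutive pairs between them. Hence
\[
n^{-1/2}\operatorname{dist}(v_i,v_{i'})=H(\ft,i)+H(\ft,i')-2\min_{i\le i''\le i'}H(\ft,i'')+O(n^{-1/8}).
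\]
So, locally uniformly in time, the tree $n^{-1/2}\cdot T_n(\lfloor2n^2t\rfloor)$ is at vanishing GHP distance, in probability, from the weighted real tree coded by the interpolated field at time $t$. The coding map is continuous from the uniform norm to the GHP topology, and the proposition follows.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\mathcal X(t))_{t\ge0}$ be a limit point given by Proposition \ref{prop:tight}. By \eqref{eq:static}, each $\mathcal X(t)$ is a BCRT. Define $F_\fs$ on weighted real trees by sampling independent points. In a BCRT these points almost surely span a binary tree with positive edge lengths, and its shape is unchanged by small perturbations of the distances. So, along the subsequence, the values of polynomials at finitely many times converge jointly with the trees.

Define the formal product $F_\fs*F_{\fs'}$ as the sum of $F_{\fs''}$ over the shapes $\fs''$ whose first leaves span $\fs$ and whose remaining leaves span $\fs'$. Since marks span a shape with high probability, $FF'-F*F'\to0$ in $L^2(\pi_n)$ for all polynomials $F,F'$. Let $t_1<\dots<t_r$, and let $F_1,\dots,F_r$ be polynomials. Set
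\[
\widehat F_r=F_r,\qquad\widehat F_i=F_i*e^{D(t_{i+1}-t_i)\cL}\widehat F_{i+1},\quad i<r .
\]
The Markov property, stationarity and Theorem \ref{thm:semigroup} give
\[
\pE\prod_{i=1}^rF_i(\mathcal X(t_i))=\pE\,\widehat F_1(\cT(0)).
\]
Apply the same computation to the Aldous chain driven by a Poisson clock, at the times $Dt_1,\dots,Dt_r$. For that chain the speed \eqref{eq:D} is one, and the limit is $\cT$ by the theorem of \cite{FPRW23} recalled in the introduction. Therefore
\[
\pE\prod_{i=1}^rF_i(\mathcal X(t_i))=\pE\prod_{i=1}^rF_i(\cT(Dt_i)).
\]
On a BCRT, products of polynomials are polynomials. So the bounded families $(F_\fs(\mathcal X(t_i)))_{\fs,i}$ and $(F_\fs(\cT(Dt_i)))_{\fs,i}$ have the same moments, and hence the same law.

Finally, a BCRT is almost surely a measurable function of the numbers $F_\fs$. To see this, let $\fs_k$ be the shape spanned by the first $k$ points of an i.i.d.\ sample. In Aldous's line-breaking construction \cite{CRT3}, the subtree spanned by these points has length $\ell_k\sim\sqrt{2k}$, and branch points arrive on each existing path at unit rate per unit length as the total length grows. So the graph distance in $\fs_k$ between two given leaves, or between a leaf and the root, divided by $\sqrt{2k}$, converges almost surely to their distance in the BCRT. Thus the sequence $(\fs_k)$ determines the tree. The conditional law of this sequence, given the tree, is specified by the $F_\fs$. Hence these numbers determine the tree as well.

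It follows that $(\mathcal X(t_i))_{i\le r}$ and $(\cT(Dt_i))_{i\le r}$ have the same law. So every limit point has the law of $(\cT(Dt))_{t\ge0}$, which proves the theorem.
\end{proof}

\end{document}
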